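# The instanton homology of the dodecahedron: a counterexample to the Kronheimer–Mrowka conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kronheimer and Mrowka conjectured that the dimension of the $SO(3)$ instanton homology $J^\sharp$ of a planar web equals its number of Tait colorings. This would imply the four color theorem. We disprove the conjecture: the dodecahedron has 60 Tait colorings, and its instanton homology has dimension 64. We also show that its Khovanov–Robert homology has dimension 58, and that the gauge-theoretic and combinatorial evaluations of closed foams in $\mathbb R^3$ agree. No computer calculation is used.

## 1. Introduction

Let $\mathbb F=\mathbb Z/2$. Kronheimer and Mrowka [KM1] associate an $\mathbb F$-vector space $J^\sharp(K)$ to each web (embedded trivalent graph) $K\subset\mathbb R^3$. They prove that it is nonzero if $K$ is planar and bridgeless. The four color theorem would therefore follow from their conjecture, in which $\operatorname{Tait}(K)$ is the number of proper 3-colorings of the edges.

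**Conjecture** [KM1, Conjecture 1.2]. If $K$ is planar, then $\dim J^\sharp(K)=\operatorname{Tait}(K)$.

The following was known.

- The conjecture holds for webs that can be reduced using faces with at most four sides [KM1].
- Its analogues hold for a deformation $J^\sharp(K;\Gamma)$ [KM3] and for $SU(3)$ instanton homology [KM4]. The first gives $\dim J^\sharp(K)\ge \operatorname{Tait}(K)$ for planar $K$.
- Khovanov and Robert [KR] constructed a combinatorial counterpart $J^\flat$, with $\dim J^\flat(K)\le\operatorname{Tait}(K)$, and asked whether equality always holds.
- Boozer [B2] showed that the functors $J^\flat$ and $J^\sharp$ differ, and noted that this does not refute the conjecture.
- For the dodecahedron $D$, the smallest nonreducible web, $\operatorname{Tait}(D)=60$. The best bounds were $58\le\dim J^\flat(D)\le 60\le \dim J^\sharp(D)\le 68$; see [B1].

A proof of the conjecture was proposed in the preprint [Z], but the later papers [B2, KM4] treat it as open. We show that it is false.

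**Theorem A.** $\dim J^\sharp(D)=64$.

It cannot be repaired by a constant factor.

**Corollary B.** There are $c>1$ and 3-connected planar webs $W_n$ with $48n$ vertices, $n\geq 3$, such that $\dim J^\sharp(W_n)\ge c^n\operatorname{Tait}(W_n)>0$.

We also answer the question of Khovanov and Robert.

**Theorem C.** $\dim J^\flat(D)=58$, and the Khovanov–Robert state space $\langle D\rangle$ is not free over $\mathbb F[E_1,E_2,E_3]$.

Both theorems use the following comparison. Its undeformed version was known for oriented foams [X]. The element $P$ is recalled in §2.3.

**Theorem D.** For every closed dotted foam $F\subset\mathbb R^3$, the instanton evaluation $J^\sharp(F;\Gamma)$ is the Khovanov–Robert evaluation of $F$ at $(E_1,E_2,E_3)=(0,P,0)$. In particular $J^\sharp(F)=J^\flat(F)$.

**Outline.** Modifying $D$ at one edge gives three reducible webs. The exact triangles compute $J^\sharp(D)$ from these, up to one secondary map $\delta$:
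$$\dim J^\sharp(D)=64-2\operatorname{rank}\delta .$$
Theorem D and commutative algebra reduce $\delta$ to a $2\times2$ matrix, from degrees $\{-2,0\}$ to degrees $\{0,2\}$. The conjecture requires this matrix to be invertible. But instantons have nonnegative action, and we deduce that $\delta$ raises degree by at most 1. This kills three entries and already disproves the conjecture. Local coefficients kill the fourth.

## 2. Background

### 2.1 Foams and local relations

A foam is *planar* if it lies in $[0,1]\times\mathbb R^2$. Facets may carry dots, and a polynomial in dots denotes a linear combination of foams. We write $\Sigma^\dagger$ for $\Sigma$ with time reversed, and put
$$\deg\Sigma=2\,\#\{\text{dots}\}-2\chi(\Sigma)-\chi(\text{seam graph})-\Sigma\cdot\Sigma. \tag{1}$$
The self-intersection number is taken relative to the blackboard framings of the boundary diagrams [KM4, §8]. It vanishes for planar foams. Degree is additive under composition.

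For a face bounded by a circle, bigon or triangle, let $p$ be the standard foam removing it, and let $\iota=p^\dagger$. A square has two resolutions, obtained by deleting a pair of opposite sides, with foams $p_i$ and $\iota_i=p_i^\dagger$. We use the following local relations, with parameters $E_2,E_3$.

- **(L1)** A dot satisfies $u^3+E_2u+E_3=0$. The three dots at a seam have elementary symmetric functions $0,E_2,E_3$.
- **(L2)** A small sphere with $0,1,2$ dots equals $0,0,1$. A small theta foam with $(i,j,0)$ dots, $i\le2$, $j\le1$, equals $1$ if $(i,j)=(2,1)$ and $0$ otherwise.
- **(L3)** For a circle, $\mathrm{id}=(u^2+uu'+u'^2+E_2)\,\iota p$, with $u,u'$ on the two discs.
- **(L4)** For a bigon, $\mathrm{id}=(u+u')\,\iota p$, with $u$ on one half-disc of $\iota$ and $u'$ on the opposite half-disc of $p$.
- **(L5)** For a triangle, $\mathrm{id}=\iota p$.
- **(L6)** For a monogon, $\mathrm{id}=0$.
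- **(L7)** For a square, $\mathrm{id}=\iota_1p_1+\iota_2p_2$.

Read sideways, (L4) says:

- **(L4′)** Unzipping an edge and zipping it again equals $(u+u')\,\mathrm{id}$, with $u,u'$ on diagonally opposite legs.

A planar web is *reducible* if it is empty, or if it has a circle, bigon, triangle or square face all of whose reductions are reducible. Iterating the relations gives $\operatorname{Tait}(K)$ *standard foams* from $\emptyset$ to a reducible web $K$. They are dotted composites of the foams $\iota$.

Put $[2]=q+q^{-1}$ and $[3]=q^2+1+q^{-2}$. The graded count $\rho(K)=\sum q^{\deg F}$ of standard foams acquires a factor $[3]$, $[2]$ or $1$ from a circle, bigon or triangle. It is additive over the two resolutions of a square.

### 2.2 The Khovanov–Robert evaluation

We set $E_1=0$. Let
$$S=\mathbb F[X_1,X_2,X_3]/(X_1+X_2+X_3),\qquad A=\mathbb F[E_2,E_3]\subset S,$$
where $\deg X_i=2$ and the $E_i$ are the elementary symmetric functions.

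For a Tait coloring $c$ of a planar web $K$, let $n_k(c)$ be the number of circles formed by the edges not colored $k$. A planar foam $F:\emptyset\to K$ has *coordinates*
$$F(c)=\sum_{\tilde c}\ \prod_{\text{dots }u}X_{\tilde c(u)}\prod_{k=1}^3X_k^{(n_k(c)-\chi(F_k))/2}. \tag{2}$$
Here $\tilde c$ runs over the colorings of the facets that extend $c$ and have three colors at each seam. The surface $F_k$ is the union of the facets not colored $k$.

For $K=\emptyset$ this is the evaluation $\langle F\rangle$ of [KR]. It lies in $A$, is homogeneous of degree $\deg F$, and satisfies (L1)–(L7).

Let $M(K)$ be the graded $A$-module spanned by the coordinate vectors of all planar foams $\emptyset\to K$. Planar foams induce maps between these modules. There is an $A$-valued pairing
$$(F,G)=\langle G^\dagger F\rangle=\sum_cF(c)G(c)\prod_kX_k^{-n_k(c)}. \tag{3}$$
The space $J^\flat(K)$ is $M(K)\otimes_A\mathbb F$ modulo the radical of this pairing. For reducible $K$, the standard foams are a basis of $M(K)$ and the pairing is perfect [KR, §3].

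### 2.3 Instanton homology

Write $J=J^\sharp$. Let $\mathcal O$ be the localization of $\mathbb F[T_1^{\pm1},T_2^{\pm1},T_3^{\pm1}]$ at $(1,1,1)$, and let $J(K;\mathcal O)$ be the corresponding localization of $J^\sharp(K;\Gamma)$. The maximal ideal of $\mathcal O$ contains the nonzero element
$$P=T_1T_2T_3+T_1T_2^{-1}T_3^{-1}+T_1^{-1}T_2T_3^{-1}+T_1^{-1}T_2^{-1}T_3 .$$
We make $\mathcal O$ an $A$-algebra by $E_2\mapsto P$, $E_3\mapsto0$. We use the following results.

**(I1) Construction** [KM1, KM3]. $J(K;\mathcal O)$ is the homology of a finite free differential $\mathcal O$-module. Its reduction modulo the maximal ideal computes $J(K)$, compatibly with foam maps. Both groups vanish if $K$ has an embedded bridge.

By the dimension formula [KM1, Proposition 2.6], a closed foam of degree $m$ is evaluated by counting instantons of action $\kappa=m/16$. Over $\mathcal O$, these are weighted by monomials whose exponents are curvature integrals. So the value is zero if $m<0$, and is the same over $\mathcal O$ as over $\mathbb F$ if $m=0$.

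**(I2) Excision** [KM1, §4], [KM3, §3.3]. $J$ takes split unions to tensor products, naturally. Hence, if foams agree outside a 4-ball and meet its boundary in a web $Q$, any linear relation among their classes in $J(Q)$ holds among their maps. The same is true over $\mathcal O$ when $J(Q;\mathcal O)$ is free. Conversely, a local identity of maps that holds in all webs holds in $J(Q)$: apply it in the double of the source tangle.

**(I3) Relations.** $J$ satisfies (L1)–(L7) with $E_2=E_3=0$. For reducible $K$, the standard foams are a basis of $J(K)$ with invertible pairing matrix [KM1, §§5–6]. The functor $J(-;\mathcal O)$ satisfies (L1) [KM3].

**(I4) Exact triangles** [KM2]. Consider webs that agree outside a ball with endpoints NW, NE, SW, SE. Inside the ball, $K_0$ has arcs NW–NE and SW–SE, $K_1$ has arcs NW–SW and NE–SE, and $K_2$ has a crossing, with the sign of [KM2]. The web $L_i$ is $K_i$ with an edge joining the two arcs. The standard foams give exact triangles
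$$L_1\xrightarrow{f}K_0\xrightarrow{a}K_2\xrightarrow{\lambda}L_1,\qquad K_2\xrightarrow{b}K_1\xrightarrow{t}L_0\xrightarrow{r}K_2, \tag{4}$$
$$L_1\xrightarrow{\alpha}L_0\xrightarrow{\beta}L_2\xrightarrow{\gamma}L_1. \tag{5}$$
They are also exact over $\mathcal O$ [KM3, §3.3]. We use the same letter for a foam and its maps.

On $J$ we have $ba=g$ and $\lambda r=\eta$. Here $g:K_0\to K_1$ is the planar saddle, and $\eta:L_0\to L_1$ is the planar foam with one tetrahedral point. The planar foams $f,g,t,\eta$ have degrees $1,2,1,1$.

The proof of (5) in [KM2, §§5–7] constructs maps $j,j'$ of Floer complexes with
$$dj+jd=\beta\alpha,\qquad dj'+j'd=\gamma\beta,\qquad \gamma j+j'\alpha\simeq \mathrm{id}. \tag{6}$$
They count instantons over one-parameter families of metrics on the foams $\beta\alpha$ and $\gamma\beta$.

**Lemma 2.1.** We have $\deg a=\deg b=1$, $\deg\lambda=\deg r=\frac12$, and $\deg(\gamma\beta\alpha)=\frac52$.

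*Proof.* The closed foam $\Psi_n$ of [KM2, §4] has Euler number $n+1$, self-intersection $2-n/2$, and $\binom n2$ tetrahedral points. By (1), summing with $\Psi_0$ at a facet, or with $\Psi_2$ at a tetrahedral point, preserves degree. Summing with $\Psi_3$ at a tetrahedral point adds $\frac12$.

With these sums, there are identities of foams
$$ba=g\#\Psi_0,\qquad \lambda r=\eta\#\Psi_2,\qquad \beta\alpha=\gamma^\dagger\#\Psi_3$$
([KM2, §§5, 9]; see also [KM4, §6]). The double $\gamma\gamma^\dagger$ has zero self-intersection and degree 2, which gives the last claim.

A quarter turn, followed by reflection in the plane and time reversal, preserves $K_2$ and the orientation of 4-space. It exchanges $a$ with $b$ and $\lambda$ with $r$. This gives the other claims. ∎

## 3. Proof of Theorem D

**Lemma 3.1.** Let $Q$ be reducible.

(a) $J(Q;\mathcal O)$ is free on the standard foams, and its elements are determined by their pairings with the standard foams.

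(b) Let $-m$ be the lowest degree of a standard foam. A relation in $J(Q)$ among foams of degree $-m$ also holds over $\mathcal O$.

*Proof.* Since $\mathcal O$ is local, we can cancel contractible summands until the differential vanishes modulo the maximal ideal. The standard foams give cycles whose reductions form a basis. By Nakayama's lemma these cycles are a basis, so the differential is zero. Their pairing matrix is invertible because its reduction is. This proves (a).

Standard foams have degree at most $m$. So (b) can be tested on closed foams of degree at most 0, where (I1) applies. ∎

In particular, $ba=g$ and $\lambda r=\eta$ hold over $\mathcal O$. The relevant webs $Q$ are the circle and the tetrahedron.

**Lemma 3.2.** $J(-;\mathcal O)$ satisfies (L1)–(L6).

*Proof.* We use (I2) throughout. Relation (L1) is (I3), and (L2) involves only degrees at most 0. The boundary web in (L6) has a bridge. Relation (L5) is a case of Lemma 3.1(b), with $Q$ the triangular prism and $m=3$.

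Pairing (L3) with standard foams gives dotted spheres. Pairing (L4) with standard foams gives dotted theta foams and dotted spheres with two bubbles. The former are evaluated by (L1)–(L2), and the latter by (L1)–(L3). So these pairings agree with their Khovanov–Robert values, for which the relations hold. Now apply Lemma 3.1(a), first to (L3) and then to (L4). ∎

*Proof of Theorem D.* Let $Z$ be the difference of the two evaluations, with values in the fraction field of $\mathcal O$. It satisfies the linear relations (L1)–(L6), and $Z(\emptyset)=0$. We show that $Z=0$.

As in the edge decomposition of [KM3], $\epsilon=u^2/P$ is idempotent. Insert $1=\epsilon+(1+\epsilon)$ on every facet. Call a facet *solid* if it carries $\epsilon$, and a *membrane* if it carries $1+\epsilon$. A dot is invertible on a solid facet and zero on a membrane. Idempotents can be duplicated, so these labels persist when a facet is cut.

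By (L1), a term vanishes unless each seam meets exactly one membrane. The solid facets then form a closed surface $\Sigma\subset\mathbb R^3$.

*Step 1: reduce to the case that $\Sigma$ is a union of spheres.* If it is not, it has a compressing disc $\Delta$, which we take transverse to the foam. A slightly larger disc meets the foam in a web $W$. This web consists of the circle $\partial\Delta$, membrane circles and arcs inside it, and membrane legs outside it. Nearby, the foam is $W\times I$. We simplify the middle cross-section as follows.

- Remove the inner circles by (L3), innermost first.
- If two outside legs are consecutive on $\partial\Delta$, apply (L4′) to the edge between them. One dot is zero and the other is invertible, so the identity factors through the unzip. This detaches the two legs, and we shrink the disc to exclude them.
- If no two outside legs are consecutive, an outermost inside arc cuts off a bigon or a triangle. Remove it by (L4) or (L5).

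In the last two moves, $\Sigma$ meets the relevant ball in a disc both before and after. So $\Sigma$ and $\partial\Delta$ change only by isotopy.

We end with a circle having at most one leg. If it has one, the term vanishes by (L6). If it has none, (L3) compresses $\Sigma$. This lowers the sum of the squares of the genera of its components, so the process terminates.

*Step 2: remove tetrahedral points.* The seams form two systems of circles on $\Sigma$, bounding membranes on its two sides. Their crossings are the tetrahedral points. On a sphere, each circle has an even number of crossings. So if crossings exist, some seam edge joins two distinct ones.

A neighborhood of that edge is the right side of (L5). Replacing it by the left side removes both points and preserves $\Sigma$.

*Step 3: remove seams.* The seams are now disjoint circles on spheres. An innermost one bounds a disc facet. Apply (L3) along parallel copies of this disc on both sides. This splits off a small theta foam, which we erase by (L1) and (L2). Repeat until no seams remain.

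*Step 4.* The foam is now a closed surface. Compress it to spheres by (L3), and erase them, innermost first. The result is a multiple of $Z(\emptyset)=0$. ∎

**Corollary 3.3.** For reducible $K$ and $R=\mathbb F$ or $\mathcal O$, we have $J(K;R)=M(K)\otimes_AR$, naturally for planar foams between reducible webs. In particular $J(K)$ is graded.

*Proof.* Both sides have the standard basis, and matrix entries are determined by closed planar foams. ∎

## 4. The foam module of the dodecahedron

Fix an edge $e$ of $D$, and regard $D$ as $L_0$ with central edge $e$. Then $K_0$, $K_1$, $L_1$ are obtained by deleting, unzipping and flipping $e$. Put $\vartheta=[2][3]$, the value of $\rho$ on the theta web.

**Lemma 4.1.** These three webs are reducible, and
$$\rho(K_1)=3[2]\vartheta,\qquad \rho(L_1)=6[2]\vartheta,\qquad \rho(K_0)=[2]\vartheta+([2]^2+2)\vartheta .$$
Their Tait numbers are therefore $36$, $72$ and $48$.

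*Proof.* Number the faces of $D$ so that $e$ separates 1 from 2, face 12 is unbounded, and the neighbors in cyclic order are as follows.

| Face | Neighbors | Face | Neighbors |
|---|---|---|---|
| 1 | 2, 3, 5, 6, 4 | 7 | 2, 3, 9, 12, 8 |
| 2 | 1, 3, 7, 8, 4 | 8 | 2, 4, 10, 12, 7 |
| 3 | 1, 5, 9, 7, 2 | 9 | 3, 5, 11, 12, 7 |
| 4 | 1, 6, 10, 8, 2 | 10 | 4, 6, 11, 12, 8 |
| 5 | 1, 3, 9, 11, 6 | 11 | 5, 6, 10, 12, 9 |
| 6 | 1, 4, 10, 11, 5 | 12 | 7, 8, 10, 11, 9 |

Resolving a square merges it with two opposite neighbors. The tetrahedron has $\rho=\vartheta$. One square resolution gives $2[2]\vartheta$ for the cube and $([2]^2+1)\vartheta$ for the pentagonal prism.

In $K_1$, faces 3 and 4 are merged. Collapse the triangles 1 and 2, and resolve the square 5.

- Merging 6 and 9 makes 11 a triangle. Collapsing it leaves a cube, contributing $2[2]\vartheta$.
- Merging 3 and 11 makes 6 a bigon. Remove it, and then the successive triangles 9, 7, 8. A theta web remains, so this contributes $[2]\vartheta$.

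In $L_1$, face 1 is a square. Each of its resolutions is, up to a rotation of $D$ about face 1, the web $K_1$ with triangle 1 collapsed.

In $K_0$, faces 1 and 2 are merged. Resolve the square 3.

- Merging 1 and 9 makes 5 and 7 triangles. Collapsing them leaves a pentagonal prism, contributing $([2]^2+1)\vartheta$.
- Merging 5 and 7 makes 9 a triangle. Collapse it and resolve the square 4. Merging 1 and 10 creates triangles 6 and 8. Merging 6 and 8 creates a triangle 10 and a bigon 1. In each case, removing these faces leaves a tetrahedron. The contribution is $\vartheta+[2]\vartheta$. ∎

Thus $M(K_1)$ and $M(L_1)$ lie in even degrees. The module $M(K_0)=M^{\rm ev}\oplus M^{\rm odd}$ has even part of graded rank $[2]\vartheta$ and odd part of graded rank $([2]^2+2)\vartheta$.

**Lemma 4.2.** If $K$ is reducible, all coordinates of elements of $M(K)$ lie in $S$. For every coloring $c$ and color $k$, there is a foam $F$ for which $F(c)$ is a monomial in the two variables other than $X_k$.

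*Proof.* A coloring $c$ of the target of a foam $\iota$ extends over $\iota$ in at most one way. If it extends and induces $c'$ on the source, then (2) gives $(\iota F)(c)=\mu F(c')$. The factor $\mu$ is the product of those $X_i$ for which the surface avoiding color $i$ has a saddle splitting one circle into two.

For a circle, bigon or triangle, every coloring extends and there are no saddles. If the sides of a square use three colors, the coloring extends over one resolution, again without saddles. If the sides alternate between colors $i$ and $i'$, it extends over both resolutions. Then $\mu\in\{1,X_i\}$ for one and $\mu\in\{1,X_{i'}\}$ for the other, so we can avoid $X_k$. Both claims follow by induction. ∎

Classically, $D$ has 60 Tait colorings and 30 Hamiltonian cycles. Each Hamiltonian cycle is the set of edges not colored $k$ in exactly two colorings. This accounts for all 60, so $n_k(c)=1$ for every $c$ and $k$.

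Normalize colorings by fixing the colors at one vertex away from $e$. There are ten normalized colorings, and coordinate vectors are determined by their values on these. Let $\Lambda=S^{10}$ be the module of vectors with polynomial coordinates. Its constant vectors have degree $-3$. The pairing (3) on $\Lambda$ is a sum of ten copies of the pairing for the theta web, so it is perfect.

Call a coloring *parallel* at an edge if the two neighboring edges along an adjacent face have the same color, and *crossed* otherwise. In any coloring, exactly two edges of each pentagon are parallel. By edge-transitivity, four normalized colorings are parallel at $e$ and six are crossed. Accordingly,
$$\Lambda=\Lambda_\parallel\oplus\Lambda_\times=S^4\oplus S^6 .$$

A coloring of $D$ extends over $t$ exactly when it is parallel at $e$, and over $\eta^\dagger$ exactly when it is crossed. The extension is unique. The factor $\mu$ is 1, because $n_k(c)=1$ rules out splitting saddles. The composites $tg$ and $\eta^\dagger f^\dagger$ have no colorings. So we have complexes
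$$\mathcal B:\ M^{\rm ev}\xrightarrow{g}M(K_1)\xrightarrow{t}\Lambda_\parallel,\qquad \mathcal D:\ M^{\rm odd}\xrightarrow{f^\dagger}M(L_1)\xrightarrow{\eta^\dagger}\Lambda_\times .$$

**Proposition 4.3.** Each of $\mathcal B$ and $\mathcal D$ is a free resolution of the $A$-module $\mathbb F$, placed in degree $-3$.

*Proof.* *The first maps are injective.* Every coloring of $K_0$ extends over $g$ or over $f^\dagger$, and the corresponding coordinate is multiplied by a nonzero monomial. So $(g,f^\dagger)$ is injective on $M(K_0)$. By parity, $g$ kills $M^{\rm odd}$ and $f^\dagger$ kills $M^{\rm ev}$.

*The last maps have cokernels of finite length.* Let $I$ be the image of either map. It is closed under dots on the edges of $D$. The dots at the chosen vertex make it an $S$-submodule. Let $\xi\ne0$ be a point of $\operatorname{Spec}S$ over $\overline{\mathbb F}$. At most one $X_k$ vanishes at $\xi$. By Lemma 4.2, each coordinate is therefore nonzero at $\xi$ on some element of $I$.

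Choose $k$ such that $X_k(\xi)$ differs from the other two values $X_i(\xi)$. A normalized coloring is determined by its edges of color $k$, because the other edges form a single cycle. So dots separate the normalized colorings at $\xi$. Hence $I$ surjects onto the fiber at $\xi$, and the cokernel is supported at the origin.

*The Euler characteristics.* The Hilbert series of $A$, multiplied by $\vartheta$, is $q^{-3}(1-q^2)^{-2}$. In units of this series, Lemma 4.1 gives the Euler characteristics
$$4-3q[2]+q^3[2]=(1-q^2)^2,\qquad 6-6q[2]+q^2([2]^2+2)=(1-q^2)^2 .$$
So each complex has Euler characteristic $q^{-3}$. It follows that the middle homology also has finite length.

The middle homology lies in the cokernel of the first map. That cokernel has projective dimension at most 1 over $A=\mathbb F[E_2,E_3]$, so it has no nonzero submodule of finite length. Thus the middle homology vanishes, and the last cokernel has Hilbert series $q^{-3}$. ∎

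Let $\phi_\parallel:\Lambda_\parallel\to\mathbb F$ and $\phi_\times:\Lambda_\times\to\mathbb F$ be the augmentations, extended by zero to $\Lambda$.

**Proposition 4.4.** $M(D)$ is either $\Lambda$ or $\ker(\phi_\parallel+\phi_\times)$. In particular it projects onto both $\Lambda_\parallel$ and $\Lambda_\times$.

*Proof.* By Proposition 4.3, $M(D)$ contains $\ker\phi_\parallel\cap\ker\phi_\times$, and hence contains $E_2\Lambda$ and $E_3\Lambda$. For $x\in M(D)$ and $z\in\Lambda$, both $E_2\cdot(x,z)$ and $E_3\cdot(x,z)$ therefore lie in $A$. So $(x,z)\in A$. Since the pairing on $\Lambda$ is perfect, $M(D)\subset\Lambda$.

It remains to find the annihilator of the degree $-3$ part of $M(D)$ in the dual of $\mathbb F^{10}$. It lies in the span of $\phi_\parallel$ and $\phi_\times$. Regarding foams as lying in a 3-ball shows that it is invariant under the rotation group $A_5$, which permutes the ten classes of colorings. This group acts trivially on any $\mathbb F$-representation of dimension at most 2. So the support of each element of the annihilator is a union of orbits.

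Every coloring has both parallel and crossed edges, so every orbit contains both types at $e$. Hence neither $\phi_\parallel$ nor $\phi_\times$ is in the annihilator. ∎

A graded free resolution of $\mathbb F$ is the direct sum of the Koszul complex on $E_2,E_3$ and a contractible complex. Up to contractible summands, $\mathcal B$ therefore has generators $w;\ y_0,y_2;\ v$, with
$$g(w)=E_3y_0+E_2y_2,\qquad t(y_0)=E_2v,\qquad t(y_2)=E_3v. \tag{7}$$
Likewise, the dual complex $\mathcal D^*:\Lambda_\times\xrightarrow{\eta}M(L_1)\xrightarrow{f}M^{\rm odd}$ has generators $v';\ x_0,x_{-2};\ w'$, with
$$\eta(v')=E_2x_0+E_3x_{-2},\qquad f(x_0)=E_3w',\qquad f(x_{-2})=E_2w'. \tag{8}$$
The subscripts on $x$ and $y$ are their degrees in $M(L_1)$ and $M(K_1)$.

## 5. The action estimate

**Proposition 5.1.** Suppose $L_1,K_0,K_1$ are reducible planar webs. Let $x\in J(L_1)$ be homogeneous of degree $n$, with $f(x)=0$. Then there is $\tilde x\in J(K_2)$ such that $\lambda(\tilde x)=x$ and $b(\tilde x)$ has no component of degree greater than $n+1$.

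### 5.1 Levels

We filter the Floer complex $C(K)$ over $\mathbb F$ by a combination of index and action. For related uses of the Chern–Simons filtration, see [DS].

Consider connections on an undotted foam $\Sigma$, with incoming limit $\mathfrak a$ and outgoing limit $\mathfrak b$. The index theorem has the form
$$2\operatorname{ind}=16\kappa+\ell(\mathfrak b)-\ell(\mathfrak a)-\deg\Sigma, \tag{9}$$
where the real boundary term $\ell$ depends only on the critical point. For closed foams this is [KM1, Proposition 2.6]. The general case follows by additivity of index, action and degree. We normalize $\ell=0$ on the generator of $C(\emptyset)$. The same formula holds on any orbifold cobordism of the type used in [KM1], with a constant depending on the cobordism in place of $\deg\Sigma$.

The *level* of a chain is the largest value of $\ell$ on a generator appearing in it. A map has level at most $m$ if it raises levels by at most $m$.

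A count with $k$ dots over an $s$-parameter family of metrics uses solutions of index $k-s$. Instantons have $\kappa\ge0$. So (9) gives:

> **(∗)** A map defined by counting instantons on a dotted foam $\Sigma$ over an $s$-parameter family has level at most $\deg\Sigma-2s$.

In particular, the usual homotopies for composing cobordisms and changing auxiliary data have level at most $\deg\Sigma-2$.

For the perturbed equations one only has $\kappa\ge-\varepsilon$. Here $\varepsilon$ tends to zero with the size of the perturbations, uniformly in neck lengths. We compose a fixed finite number of maps, and the final inequality is between integers. We therefore take all perturbations small and omit these errors.

**Lemma 5.2.** If $K$ is reducible, every boundary $z\in C(K)$ of level at most $m$ equals $dy$ for some $y$ of level at most $m-2$.

*Proof.* Write the relation (L3), (L4), (L5) or (L7) that reduces $K$ as $\mathrm{id}=\sum\iota_ip_i$, absorbing the dots into the foams. Each term has degree 0. We claim that on $C(K)$
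$$\mathrm{id}+\sum\iota_ip_i=dh+hd,\qquad\text{with $h$ of level at most }-2. \tag{10}$$
Given this, induction provides $y_i$ with $dy_i=p_iz$ and level at most $m+\deg p_i-2$. Then $y=hz+\sum\iota_iy_i$ works. The induction starts with $C(\emptyset)=\mathbb F$.

To prove (10), let $N_i$ be the local foams in the relation, including the identity term. Their common boundary $Q$ is a two-component unlink, a circle with two bigons, a triangular prism or a cube. In each case there are arbitrarily small perturbations with exactly $\dim J(Q)$ critical points [KM1, §5].

The first three cases are Morse–Bott. The cube is treated in [KM1, Lemma 5.12], and we check that the perturbation can be small. The orbifold is $T^3/(\mathbb Z/2)^2$. Its flat connections form three intervals with a common endpoint, parametrized by holonomy angles $\theta_i\in[0,\pi]$. They are Morse–Bott except at that endpoint, where the Chern–Simons functional has Kuranishi model $\theta_1\theta_2\theta_3$.

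Perturb by $\varepsilon(\cos\theta_1+\cos\theta_2-\cos\theta_3)$. Near the common endpoint, the critical point equations give $\theta_1\theta_2\theta_3=\pm\varepsilon\theta_i^2(1+o(1))$, with both signs occurring. This forces $\theta=0$. So only the four endpoints remain critical. Each contributes a real flag manifold and hence six generators, for a total of 24.

Thus $d=0$ on $C(Q)$, and the relation $\sum N_i=0$ holds on the level of chains.

Now follow the proof of (I2). Each foam in (10) is isotopic to $\Sigma'\circ(\mathrm{id}_K\sqcup N_i)$, for one fixed foam $\Sigma':K\sqcup Q\to K$. Let $V_Q:C(K)\otimes C(Q)\to C(K\sqcup Q)$ be the map of the excision cobordism, and let $\bar V_Q$ be the map of its reverse.

Floer's proof that these are homotopy inverse compares the composite cobordism with the product, by stretching necks until the two counts coincide. The pieces by which the two cobordisms differ carry only flat connections. Corresponding solutions therefore have the same index and action. So the composite has degree 0 in (9), and the homotopies, being one-parameter counts, have level at most $-2$. Naturality of excision comes from a diffeomorphism of cobordisms and a path of metrics, so (∗) applies to it too.

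Consequently each term in (10) is homotopic to
$$\Sigma'\circ V_Q\circ(\mathrm{id}\otimes N_i)\circ\bar V_\emptyset$$
by a homotopy of level at most $-2$. These maps sum to zero, which proves (10). ∎

### 5.2 Proof of Proposition 5.1

We first make two observations about foams that are products outside the skein ball. Both follow from (I2).

(i) Such a foam between $L_1$ and $K_1$ induces zero, because its local boundary web has a bridge.

(ii) Such a foam $L_1\to K_0$ induces $\omega f$, and such a foam $\lambda':K_2\to L_1$ induces $\lambda\omega$, where $\omega$ denotes a polynomial in dots. In the second case, all terms of $\omega$ have degree at most $\deg\lambda'-\deg\lambda$.

For (ii), the local boundary is a theta web, and $f$ and $\lambda$ are each half of a theta foam. Such a half generates $J$ of the theta web under dots on two facets. The degree $m$ part of $\omega$ is detected by pairing with dotted copies of $\lambda^\dagger$. The resulting closed foams have degree $\deg\lambda'-\deg\lambda-m$, and they vanish when this is negative.

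Let $L_i^+$ be $L_i$ with an extra edge joining its NW and SW legs. Then:

- $L_1^+$ has a triangle, whose removal gives $L_1$. Let $p_\triangle,\iota_\triangle$ be the inverse isomorphisms, which have degree 0.
- $L_0^+$ has a square with resolutions $K_0$ and $K_1$. In particular it is reducible.
- $L_2^+$ has a square with resolutions $K_2$ and $K_1$. Let $p,\iota$ be the foams for the resolution $K_2$. Their degrees sum to zero.

Apply (5) and (6) to the webs $L_i^+$. Since $x$ is a sum of foam classes of degree $n$, the class $\iota_\triangle x$ is represented by a cycle $z$ of level at most $n$.

By (i) and (ii), both components of $\alpha\iota_\triangle x$ in $J(K_0)\oplus J(K_1)$ vanish. Lemma 5.2 gives $\alpha z=dy$, with $y$ of level at most $n+\deg\alpha-2$. Put
$$z'=jz+\beta y\in C(L_2^+).$$
By (6), $z'$ is a cycle, and $\gamma z'=(\gamma j+j'\alpha)z+dj'y$ is homologous to $z$. By (∗) and Lemma 2.1, the level of $z'$ is at most
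$$n+\deg\alpha+\deg\beta-2=n+\tfrac12-\deg\gamma .$$

By (L7) and (i), we have $x=p_\triangle\gamma[z']=\lambda'p[z']$, where $\lambda'=p_\triangle\gamma\iota$. Write $\lambda'=\lambda\omega$ as in (ii), and set $\tilde x=\omega p[z']$. Then $\lambda\tilde x=x$, and $b\tilde x$ has a representative of level at most
$$\left(n+\tfrac12-\deg\gamma\right)+\deg p+(\deg\gamma+\deg\iota-\deg\lambda)+\deg b=n+1 .$$

The degree $m$ component of $b\tilde x$ is detected by pairing with standard foams of degree $-m$. If $m>n+1$, such a pairing is a chain of negative level in $C(\emptyset)$, so it is zero. ∎

## 6. Proofs of the main results

Return to $L_0=D$, and let $R=\mathbb F$ or $\mathcal O$. By Theorem D, the pairings of $t(y)\in J(D;R)$ with planar foams are computed in $\Lambda\otimes R$. By Proposition 4.4, they determine the image of $y$ in $\Lambda_\parallel\otimes R$. In particular:

(a) If $y\in J(K_1;R)$ and $t(y)=0$ in $J(D;R)$, then $y$ is a cycle in $\mathcal B\otimes R$.

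Since $M(D)$ projects onto $\Lambda_\times$, we also have:

(b) Every boundary in the middle term of $\mathcal D^*\otimes\mathbb F$ lies in the image of $\eta:J(D)\to J(L_1)$.

### Proof of Theorem A

The modules $M^{\rm ev}$ and $M^{\rm odd}$ have ranks 12 and 36. By (7), (8) and Corollary 3.3, the maps $g$ and $f$ on $J$ have ranks 11 and 35. The first triangle in (4) gives
$$\dim J(K_2)=72+48-2\cdot35=50 .$$

Define
$$\delta:\ker f\to J(K_1)/\operatorname{im}g,\qquad \delta(\lambda\tilde x)=[b\tilde x].$$
This is well defined because $\ker f=\operatorname{im}\lambda$, $\ker\lambda=\operatorname{im}a$ and $ba=g$. We have $\operatorname{rank}b=11+\operatorname{rank}\delta$. The second triangle in (4) then gives
$$\dim J(D)=50+36-2\operatorname{rank}b=64-2\operatorname{rank}\delta .$$

The map $\delta$ vanishes on $\operatorname{im}\eta$, since $\eta=\lambda r$ and $br=0$. By (b) and (8), its image is spanned by $\delta(x_{-2})$ and $\delta(x_0)$. Since $tb=0$, (a) and (7) show that these lie in the span of $y_0$ and $y_2$.

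Proposition 5.1 now gives
$$\delta(x_{-2})=0,\qquad \delta(x_0)\in\mathbb F\,y_0 .$$
This already proves $\dim J(D)\ge62$.

Over $\mathcal O$ we have $E_3=0$, so $f(x_0)=0$ by (8). By exactness, $x_0=\lambda\tilde x$ for some $\tilde x\in J(K_2;\mathcal O)$. By (a), $b\tilde x$ is a cycle in $\mathcal B\otimes\mathcal O$. In that complex $t(y_0)=Pv$ and $t(y_2)=0$. Since $\mathcal O$ is a domain and $P\neq0$, the $y_0$-coefficient of $b\tilde x$ is zero.

Reducing modulo the maximal ideal gives $\delta(x_0)\in\mathbb F\,y_2$. Hence $\delta=0$ and $\dim J(D)=64$. ∎

*Remark.* The homology of $J(L_1)\to J(K_0)\to J(K_1)$ has dimension $48-35-11=2$. A remark in [KM2, §10] mentions unpublished calculations suggesting the value 5. Proposition 4.3 corrects this.

### Proof of Theorem C

Suppose $M(D)=\Lambda$. Then the generator $v$ in (7) is a combination of planar foams, which defines a class $\hat v\in J(D;\mathcal O)$. Since $v\in\Lambda_\parallel$, we have $\lambda r\hat v=\eta\hat v=0$. So $r\hat v=a(x)$ for some $x\in J(K_0;\mathcal O)$, and $g(x)=br\hat v=0$.

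By (7), $g$ is injective on $M^{\rm ev}\otimes\mathcal O$, so $x\in M^{\rm odd}\otimes\mathcal O$. By (8), $Px\in\operatorname{im}f$. Therefore $r(P\hat v)=0$, and $P\hat v=t(y)$ for some $y$.

Pairing with planar foams shows that $y$ maps to $Pv$ in $\Lambda_\parallel\otimes\mathcal O$. So its $y_0$-coefficient is 1. Its reduction in $J(K_1)$ thus lies in $\ker t$ but not in $\operatorname{im}g$. This is impossible, because $\delta=0$ gives $\ker t=\operatorname{im}b=\operatorname{im}g$.

By Proposition 4.4, it follows that
$$M(D)=\ker(\phi_\parallel+\phi_\times)\cong A^{59}\oplus(E_2,E_3).$$
This module needs 61 generators. The pairing on it is nondegenerate, so it is a quotient of the state space $\langle D\rangle$, which has rank 60 [KR]. Hence $\langle D\rangle$ is not free.

The image of $M(D)$ in the 60-dimensional space $\Lambda\otimes\mathbb F$ is a hyperplane $H$ containing everything of degree greater than $-3$. The line $H^\perp$ lies in degree 3, and hence in $H$. So $J^\flat(D)=H/H^\perp$ has dimension 58. ∎

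### Proof of Corollary B

Place a copy $D'$ of $D$ inside a face of $D$. Pair two edges of that face with two outer edges of $D'$, and join each pair by two parallel new edges. This gives a 3-connected planar web $B$ with 48 vertices and two new squares. One of the four resolutions of these squares is $D\sqcup D'$.

Fix a vertex $v_0$ of $D$. Form $W_n$ from the prism $\Pi$ with $2n$ vertices by replacing $n$ of its vertices with copies of $B\setminus v_0$. Resolve all $2n$ new squares. Both $\dim J$ and $\operatorname{Tait}$ are additive over the resolutions.

A resolution that uses resolutions $B_1,\dots,B_n$ of $B$ has Tait number
$$\operatorname{Tait}(\Pi)\prod_i\frac{\operatorname{Tait}(B_i)}6 .$$
If $m$ of the $B_i$ equal $D\sqcup D'$, this resolution is a split union of $m$ dodecahedra and a planar web. By Theorem A, (I2) and the inequality of [KM3], its $J$ has dimension at least $(16/15)^m$ times its Tait number.

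Summing over resolutions, and using $\operatorname{Tait}(D\sqcup D')=3600$, gives
$$\dim J(W_n)\ge\left(1+\frac{240}{\operatorname{Tait}(B)}\right)^n\operatorname{Tait}(W_n)>0. \qquad∎$$
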